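# Free products over an abelian algebra, continuous cores and Baumslag–Solitar group factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the factors obtained as free products of measurable fields of finite dimensional or hyperfinite algebras, amalgamated over an abelian algebra $A$, when the relative commutant of $A$ is a field of non-amenable factors. A complete invariant is a nonsingular equivalence relation, taken up to stable isomorphism. Every ergodic relation occurs. As a consequence, all almost periodic free Araki–Woods factors of type III$_1$ have the same continuous core, which answers a question of Dykema. We also obtain the complete classification of the non-amenable factors of Baumslag–Solitar and generalized Baumslag–Solitar groups. For instance, $L(BS(2,3))\cong L(BS(4,6))$.

## Introduction.

Free products of finite dimensional von Neumann algebras are now completely understood. With respect to traces, their non-amenable summands are interpolated free group factors (Dykema [1993]). This remains true with amalgamation over a finite dimensional algebra (Dykema and Redelmeier [2013]), and the interpolated free group factors are all isomorphic (OpenAI [2026]). With respect to non-tracial states, Dykema [1997] found a type III summand and computed the group $\Gamma\subseteq\mathbf R_+^*$ of its modular eigenvalues. Following Houdayer [2007], Hartglass and Nelson [2021] identified that summand with the free Araki–Woods factor $T_\Gamma$ of Shlyakhtenko [1997].

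Much less is known when the amalgam is diffuse, even if it is abelian. The continuous cores of Dykema's factors are of this kind. His Question 9.2 asks what they are in the type III$_1$ case, and whether they remember $\Gamma$.

A second example comes from the groups
$$BS(n,m)=\langle a,t\mid ta^nt^{-1}=a^m\rangle ,$$
for which
$$M_2\big(L(BS(n,m))\big)=M_2\big(L\langle a\rangle\big)*_A M_2\big(L\langle a^n\rangle\big),\qquad A=L\langle a^n\rangle\oplus L\langle a^m\rangle .$$
If $2\le|n|<|m|$, this is a non-amenable II$_1$ factor, studied by Fima [2011]. Meesschaert and Vaes [2014] proved that it remembers $|n/m|$. Their result left open what else it remembers.

We treat both examples by one theorem. Let $A=L^\infty(X,\mu)$, where $(X,\mu)$ is a standard $\sigma$-finite measure space. A *relation* will mean a countable Borel equivalence relation on $X$ that leaves $\mu$ quasi-invariant. It is *finite* if its classes are finite. Two ergodic relations are *stably isomorphic* if their restrictions to some non-null sets are isomorphic by a nonsingular bijection.

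Let $\mathcal D$ be the class of finite von Neumann algebras that are direct sums of a hyperfinite algebra and finitely many interpolated free group factors. Either part may be absent. Suppose that $Q\supseteq A$ has a faithful normal trace extending $\mu$. We call $Q$ a *block with relation $E$* if:

- $E$ is a finite relation, and $A\cap Z(Q)$ is the algebra $A^E$ of $E$-invariant functions;
- in the decomposition $Q=\int^\oplus_{X/E}Q_\zeta$ over $A^E$, almost every fiber $Q_\zeta$ belongs to $\mathcal D$.

The basic case is that of finite dimensional fibers. The relations of several blocks can together generate an arbitrary relation. It may be of type III, although the algebras have traces.

**Theorem 1.** *To every ergodic relation $R$ one can attach a II$_1$ factor $\mathcal M(R)$ with the following properties.*

(i) *Let $M=\ast_A\,Q_i$ be a free product of finitely or countably many blocks, and let $R$ be generated by their relations. Suppose that $M$ is a factor and that*
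$$A'\cap M\ \text{ is not amenable and has center } A.\tag{$*$}$$
*Then $R$ is ergodic. If $\mu$ is finite then $M\cong\mathcal M(R)$, and otherwise $M\cong\mathcal M(R)\otimes B(\ell^2)$. Every ergodic relation arises from such an $M$.*

(ii) *$\mathcal M(R)\cong\mathcal M(R')$ if and only if $R$ and $R'$ are stably isomorphic.*

(iii) *The fundamental group of $\mathcal M(R)$ is $\mathbf R_+^*$.*

Thus the number of blocks, their fibers and their weights matter only through $R$. The cores in Dykema's question correspond to the hyperfinite relation of type II.

**Theorem 2.** *Let $F_2$ act on $\mathbf Z^2$, one generator by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and the other trivially. For every countable dense subgroup $\Gamma\subseteq\mathbf R_+^*$, the continuous core of $T_\Gamma$ is isomorphic to*
$$L(\mathbf Z^2\rtimes F_2)\otimes B(\ell^2).$$
*This applies in particular to every type III$_1$ summand of a free product of two finite dimensional algebras.*

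As Dykema anticipated, this core then carries uncountably many trace-scaling flows, no two of them cocycle conjugate. For non-uniqueness of such flows on full factors, see Chakraborty and Novac [2026].

The Baumslag–Solitar groups correspond to hyperfinite relations of type III. A *generalized Baumslag–Solitar group* is the fundamental group $G$ of a finite graph of infinite cyclic groups. Let $a$ generate a vertex group. The *modular homomorphism* $\Delta:G\to\mathbf Q^*$ is defined by $\Delta(g)=q/p$ whenever $ga^pg^{-1}=a^q$ with $p\ne0$.

**Theorem 3.** *Let $G$ and $G'$ be non-amenable i.c.c. generalized Baumslag–Solitar groups. Then $L(G)\cong L(G')$ if and only if $|\Delta(G)|$ and $|\Delta(G')|$ have the same closure in $\mathbf R_+^*$. These factors have fundamental group $\mathbf R_+^*$. In particular, for $2\le|n|<|m|$ and $2\le|n'|<|m'|$,*
$$L(BS(n,m))\cong L(BS(n',m'))\iff |n/m|=|n'/m'|.$$

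For example, writing $G_{p,q}=\langle a,s,t\mid sas^{-1}=a^p,\ tat^{-1}=a^q\rangle$, we get

- $L(BS(2,3))\cong L(BS(2,-3))\cong L(BS(4,6))$, with $R$ of type III$_{2/3}$;
- $L(BS(2,4))\cong L(BS(3,6))\cong L(G_{2,4})$, with $R$ of type III$_{1/2}$;
- $L(G_{2,3})\cong L(G_{5,7})$, with $R$ of type III$_1$.

Type III$_0$ also occurs for groups. Example 7.2 gives group factors that are classified by the entropy of a toral automorphism.

Condition $(*)$ cannot be omitted. For a free ergodic probability measure preserving action of $F_n$, the crossed product remembers $n$ (Popa and Vaes [2014]). All other ergodic actions behave quite differently.

**Theorem 4.** *Let $2\le n,m\le\infty$. Let $F_n\curvearrowright X$ and $F_m\curvearrowright Y$ be ergodic probability measure preserving actions, neither of them essentially free. Then $L^\infty(X)\rtimes F_n\cong L^\infty(Y)\rtimes F_m$ if and only if the orbit relations are stably isomorphic.*

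The isomorphisms have a model in group theory. Two surjections of $F_\infty$ onto a group, each killing infinitely many free generators, differ by an automorphism of $F_\infty$. In the same way, $M$ depends only on $R$ once infinitely many free generators commuting with $A$ have been adjoined (§2). The main point is that adjoining them does not change $M$ (§4). We split off from $M$ a field of free group factors living on finite pieces of the orbits, and use the free group factor isomorphism to create the new generators there. A comparison of bimodules then spreads them over all of $X$.

The model $\mathcal M(R)$ is one of the operator-valued semicircular algebras of Shlyakhtenko [1998], [1999], who also described the cores of free Araki–Woods factors in those terms. The use of a nonsingular relation as an invariant of a II$_1$ factor is due to Meesschaert and Vaes. The "only if" part of Theorem 1(ii) combines their idea with Popa's spectral gap argument; compare Houdayer, Shlyakhtenko and Vaes [2019].

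**Contents:**

§1. Circular systems over a subalgebra
§2. Free products of blocks
§3. Some lemmas on the relative commutant
§4. Free absorption
§5. Dependence on the equivalence relation
§6. Crossed products and continuous cores
§7. Groups acting on trees
§8. Questions

## 1. Circular systems over a subalgebra.

Apart from the factors $T_\Gamma$, every algebra below has a specified faithful normal semifinite trace, which is semifinite on the subalgebras considered. Preduals are separable. Free products are taken with respect to the trace preserving expectations.

We write $M\cong_BN$ if there is a trace preserving isomorphism that is the identity on $B$. Such isomorphisms can be combined in free products over $B$. Put $\mathcal L=L(F_\infty)$.

For bimodules, $H\prec K$ means that $H$ embeds in $K^{\oplus\infty}$, and $H\sim K$ means $H\prec K\prec H$. Thus $H\sim K$ if and only if $H^{\oplus\infty}\cong K^{\oplus\infty}$.

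**Definition 1.1.** Let $H$ be a $B$–$B$ bimodule. Equip $H^{\oplus\infty}\oplus\overline H{}^{\oplus\infty}$ with the conjugation exchanging its two halves. We denote by $\Psi(B,H)$ the algebra generated by $B$ and the associated $B$-valued semicircular system.

The construction and the following properties are from Shlyakhtenko [1999]. The formulation in terms of bimodules is that of Krogager and Vaes [2019].

**Proposition 1.2.** *The trace of $B$, composed with the canonical expectation, is a trace on $\Psi(B,H)$. Moreover:*

(i) *if $H\oplus\overline H\sim K\oplus\overline K$, then $\Psi(B,H)\cong_B\Psi(B,K)$;*

(ii) *$\Psi(B,\bigoplus_kH_k)\cong_B\ast_B\,\Psi(B,H_k)$;*

(iii) *if $B\subseteq N$, then $N*_B\Psi(B,H)\cong_N\Psi(N,\,L^2(N)\otimes_BH\otimes_BL^2(N))$;*

(iv) *$\Psi(B,L^2(B))\cong_BB\otimes\mathcal L$.*

**Definition 1.3.** Let $S$ be a Borel subset of a relation on $(X,\mu)$. Form $L^2(S)$ using $\mu$ and counting measure on the sections. It is an $A$–$A$ bimodule through the two coordinates. Put
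$$\Phi(S)=\Phi(S,\mu)=\Psi(A,L^2(S)).$$
For ergodic $R$, let $\mathcal M(R)=\Phi(R,\mu)$, where $\mu$ is a probability measure in the given measure class. By Proposition 5.2, the choice of $\mu$ will not matter.

Let $\mathrm{id}$ denote the diagonal of $X\times X$. Proposition 1.2 gives, for arbitrary countable unions,
$$\Phi\Big(\bigcup_kS_k\Big)\cong_A\ast_A\,\Phi(S_k),\qquad \Phi(S)\cong_A\Phi(S\cup S^{-1}),\qquad \Phi(\mathrm{id})\cong_AA\otimes\mathcal L.\tag{1}$$

A *partial map* of $R$ is a Borel bijection between Borel subsets of $X$ whose graph lies in $R$. We identify it with its graph. By the Lusin–Novikov theorem, every Borel subset of $R$ is a countable union of partial maps.

For subalgebras of a finite algebra $M$, we write $B\preceq_MA$ if $L^2(M)$ contains a nonzero $B$–$A$ sub-bimodule that is finitely generated as a right $A$-module. This is Popa's intertwining condition. We use the following three results.

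**Theorem 1.4.**

(i) (Dykema and Redelmeier [2013].) *The class $\mathcal D$ is closed under tracial free products with amalgamation over finite dimensional subalgebras.*

(ii) (OpenAI [2026]; see also Shlyakhtenko [2026].) *Every interpolated free group factor is isomorphic to $\mathcal L$.*

(iii) (Ioana, Peterson and Popa [2008], Theorem 1.1.) *Let $M=M_1*_AM_2$ be finite, and let $B\subseteq M_1$ satisfy $B\not\preceq_{M_1}A$. Suppose $x\in M$ and $Bx\subseteq xM_k$. If $k=1$ then $x\in M_1$, and if $k=2$ then $x=0$.*

## 2. Free products of blocks.

**Remark 2.1.** To see that $Q$ is a block, it suffices to find any finite relation $E$ such that $A^E$ is central in $Q$ and the fibers over $A^E$ lie in $\mathcal D$. Indeed, $A\cap Z(Q)$ then corresponds to a subrelation of $E$, and the new fibers are direct summands of the old ones.

Suppose that the relations of blocks $Q_1,\dots,Q_n$ generate a finite relation $E$. The fiber of $Q_1*_A\cdots*_AQ_n$ at a class $\zeta$ of $E$ is the free product of the fibers, amalgamated over $\ell^\infty(\zeta)$. By Theorem 1.4(i), this free product of blocks is a block with relation $E$.

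**Lemma 2.2.** *Let $E$ be a finite relation. Then $\Phi(E)$ is a block with relation $E$ whose fibers are isomorphic to $\mathcal L$. Every block $Q$ with these properties satisfies $Q\cong_A\Phi(E)$.*

*Proof.* Let $Z=A^E$. We have $L^2(E)\cong L^2(A)\otimes_ZL^2(A)$, so Proposition 1.2 gives $\Phi(E)\cong_AA*_Z(Z\otimes\mathcal L)$. Its fibers are $\ell^\infty(\zeta)*\mathcal L$, which is isomorphic to $\mathcal L$ by Dykema [1993].

A direct integral of copies of one factor is a tensor product (Takesaki [1979], §IV.8). So both $Q$ and $\Phi(E)$ may be identified over $Z$ with $Z\otimes\mathcal L$.

Partition $X$ into Borel sets $X_j$, each meeting every $E$-class at most once. Then $A$ is generated by $Z$ and the projections $1_{X_j}$. In either copy of $A$, the center-valued trace of $1_{X_j}$ is its conditional expectation onto $Z$ with respect to $\mu$. Hence a unitary of $Z\otimes\mathcal L$ carries one family of projections to the other. $\square$

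**Lemma 2.3.** *If $Q$ is a block with relation $E$, then $Q*_A(A\otimes\mathcal L)\cong_A\Phi(E)$.*

*Proof.* The fiber at $\zeta$ is
$$Q_\zeta*_{\ell^\infty(\zeta)}\big(\ell^\infty(\zeta)\otimes\mathcal L\big).$$
It belongs to $\mathcal D$ and is not amenable. By Theorem 1.4(iii), the commutant of $1\otimes\mathcal L$ in it is $\ell^\infty(\zeta)$. Its center is therefore $\ell^\infty(\zeta)\cap Z(Q_\zeta)=\mathbf C$. So the fiber is an interpolated free group factor, and is isomorphic to $\mathcal L$. Apply Lemma 2.2. $\square$

**Proposition 2.4.** *Let $M=\ast_A\,Q_i$ be a free product of countably many blocks, whose relations $E_i$ generate $R$. Then*
$$M*_A(A\otimes\mathcal L)\cong_A\Phi(R).$$

*Proof.* The algebra $A\otimes\mathcal L$ is the free product over $A$ of any countable number of copies of itself. Attach one copy to each $Q_i$. By Lemma 2.3 and (1),
$$M*_A(A\otimes\mathcal L)\cong_A\Phi(S),\qquad S=\bigcup_iE_i.$$

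Call a *path* a sequence of partial maps $\theta_j:U_{j-1}\to U_j$, $1\le j\le n$, contained in $S$, with $U_0,\dots,U_n$ disjoint. Put $S'=\mathrm{id}\cup\theta_1\cup\dots\cup\theta_n$. The relation $E'$ generated by $S'$ is finite.

By (1), $\Phi(S')$ is the free product of the blocks $\Phi(\mathrm{id}\cup\theta_j\cup\theta_j^{-1})$. It is thus a block with relation $E'$, and Lemma 2.3 gives
$$\Phi(S')\cong_A\Phi(S')*_A\Phi(\mathrm{id})\cong_A\Phi(E').$$

Fix countably many partial maps covering $S$, and a countable algebra of Borel sets separating the points of $X$. Two distinct $R$-equivalent points are joined by an $S$-chain of distinct points, and these points lie in disjoint members of the algebra. Hence there are countably many paths, with associated sets $S'_k\subseteq S$ and relations $E'_k$, such that $R=S\cup\bigcup_kE'_k$. Therefore
$$\Phi(S)\cong_A\Phi(S)*_A\big(\ast_A\,\Phi(S'_k)\big)\cong_A\Phi(S)*_A\big(\ast_A\,\Phi(E'_k)\big)\cong_A\Phi(R).\qquad\square$$

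## 3. Some lemmas on the relative commutant.

In this section and the next, $M$, $Q_i$, $E_i$ and $R$ are as in Proposition 2.4, and $P=A'\cap M$. For a partial map $\theta:U\to U'$ of $R$, let
$$V_\theta=\{v\in1_{U'}M1_U\mid av=v\,(a\circ\theta)\ \text{ for all }a\in A\}.$$
Each $V_\theta$ is a $P$–$P$ bimodule. We have $V_\theta^*=V_{\theta^{-1}}$ and $V_\theta V_{\theta'}\subseteq V_{\theta\theta'}$.

**Lemma 3.1.** *Suppose that $Z(P)=A$. Let $f\in P$ be a projection with central support $1_Y$ in $P$.*

(i) *The spaces $V_\theta$ span a weakly dense $*$-subalgebra of $M$.*

(ii) *If $\theta:U\to U'$ is a partial map of $R$ and $U'\subseteq Y$, then the right supports of the elements of $fV_\theta$ have supremum $1_U$.*

(iii) *As $A$–$A$ bimodules, $fL^2(M)f\sim L^2(R|_Y)$.*

(iv) *$M$ is a factor if and only if $R$ is ergodic.*

*Proof.* Fix $i$, and partition $X$ into Borel sets $X_j$ meeting each $E_i$-class at most once. Let $\theta_{jk}$ send a point of $X_k$ to the $E_i$-equivalent point of $X_j$, when there is one. Since $A1_{X_j}=A^{E_i}1_{X_j}$ and $A^{E_i}$ is central in $Q_i$,
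$$1_{X_j}Q_i1_{X_k}\subseteq V_{\theta_{jk}}.\tag{2}$$
This proves (i).

For (ii), first take $f=1$. The supremum of the right supports of $V_\theta$ is invariant under conjugation by unitaries of $P$. So it equals $1_{U_0}$ for some $U_0\subseteq U$. The supremum of the left supports is then $1_{\theta U_0}$. Call $\theta$ *realized* if $U_0=U$ up to a null set.

Restrictions and inverses of realized maps are realized. So is a partial map that is a countable union of realized maps. Compositions are also realized. Indeed, let $W$ be a non-null subset of the domain of $\theta\theta'$. The left supports of $V_{\theta'}1_W$ have supremum $1_{\theta'W}$, and $V_\theta1_{\theta'W}\ne0$. Hence $V_\theta V_{\theta'}1_W\ne0$.

Let $e_x$, $x\in\zeta$, be the minimal projections of $\ell^\infty(\zeta)$. By (2), the part of $\theta_{jk}$ consisting of the pairs with $e_y(Q_i)_\zeta e_x\ne0$ is realized. These pairs generate $E_i$, because $\ell^\infty(\zeta)\cap Z((Q_i)_\zeta)=\mathbf C$. Thus every partial map of $R$ is realized.

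For general $f$, the supremum in (ii) again lies in $A$. If $fV_\theta1_W=0$, then $fPV_\theta1_W=0$, so $V_\theta1_W=1_YV_\theta1_W=0$. Thus $W\cap U$ is null, which proves (ii).

By (i), $fL^2(M)f\prec L^2(R|_Y)$. By (ii), $fV_\theta f\ne0$ for each non-null partial map of $R|_Y$. So every non-null subset of $R|_Y$ carries part of this bimodule, and (iii) follows.

Finally, $Z(M)\subseteq Z(P)=A$. Hence $Z(M)=\bigcap_iA^{E_i}=A^R$, which gives (iv). $\square$

**Lemma 3.2.** *Suppose that $Z(P)=A$ and that $R$ is ergodic. For every nonzero projection $f\in P$,*
$$L^2(M)f\otimes_AfL^2(M)\sim L^2(M)\otimes_AL^2(M)$$
*as $M$–$M$ bimodules.*

*Proof.* The left side is a sub-bimodule of the right side. For the converse, let $1_Y$ be the central support of $f$ in $P$. By ergodicity, $X$ is a countable disjoint union of domains $U_j$ of partial maps $\theta_j$ with ranges in $Y$. Put $K_j=L^2(M)1_{U_j}$. Then
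$$L^2(M)\otimes_AL^2(M)=\bigoplus_jK_j\otimes_A\overline{K_j}.$$

Let $K_j'$ be $K_j$ with $a\in A$ acting on the right as $a\circ\theta_j$. For $v\in V_{\theta_j}$, the map $\xi\mapsto\xi v^*f$ is a bounded $M$–$A$ bimodule map from $K_j'$ to $L^2(M)f$. By Lemma 3.1(ii), these maps have no common kernel. Hence $K_j'\prec L^2(M)f$.

The relative tensor product does not depend on a choice of measure. It is therefore unchanged when the middle action is transported by a nonsingular isomorphism. So
$$K_j\otimes_A\overline{K_j}\cong K_j'\otimes_A\overline{K_j'}\prec L^2(M)f\otimes_AfL^2(M).\qquad\square$$

## 4. Free absorption.

We first show that non-amenability of $P$ is visible on finite pieces of the orbits.

**Lemma 4.1.** *If $P$ is not amenable, then $M=N*_AN_1$, where $N$ is a non-amenable block.*

*Proof.* Index the blocks by the positive integers, adding copies of $A$ if necessary. Fix $n$, and give $X$ the distance of the locally finite graph $E_1\cup\dots\cup E_n$.

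There is a countable Borel partition of $X$ into sets $Y$ whose distinct points are at distance greater than $2n$. To obtain it, enumerate a countable separating algebra of Borel sets. Label $x$ by the first set that contains $x$ and no other point within distance $2n$ of $x$.

Fix such a $Y$, and let $Y_r$ be its $r$-neighborhood. For $i\le n$, let $z_i\in A\cap Z(Q_i)$ be the indicator of the $E_i$-saturation of $Y_{n-1}$. Then
$$Q_i=\big(Q_iz_i+A(1-z_i)\big)*_A\big(Az_i+Q_i(1-z_i)\big).$$
Let $N_{n,Y}$ be generated by the first of these two algebras, for $i=1,\dots,n$. It is a free factor of $M$ over $A$. Every nontrivial class of these $n$ blocks lies in one of the balls of radius $n$ about the points of $Y$. These balls are finite and disjoint. By Remark 2.1, $N_{n,Y}$ is a block.

For $q\in Q_i$, $i\le n$ and $1\le r\le n$, we have
$$1_{Y_{r-1}}\,q=1_{Y_{r-1}}(qz_i)1_{Y_r}.$$
Consequently $1_Yw\in N_{n,Y}$ whenever $w$ is a product of at most $n$ elements of $Q_1\cup\dots\cup Q_n$. The expectation $E_P$ is obtained by averaging over the unitaries of $A$. So $1_YE_P(w)=E_P(1_Yw)$ also lies in $N_{n,Y}$.

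Let $P_n$ be generated by $A$ and these elements $E_P(w)$. We have shown that $P_n1_Y\subseteq N_{n,Y}$. If every $N_{n,Y}$ were amenable, then every $P_n=\bigoplus_YP_n1_Y$ would be amenable. The $P_n$ increase and generate $P$, so $P$ would be amenable. $\square$

**Theorem 4.2.** *If $M$ is a factor satisfying $(*)$, then*
$$M\cong_AM*_A(A\otimes\mathcal L)\cong_A\Phi(R).$$

*Proof.* Write $M=N*_AN_1$ as in Lemma 4.1, and let $Z=A\cap Z(N)$. The non-amenable part of each fiber of $N$ is a finite direct sum of interpolated free group factors. Selecting one of them measurably, we obtain a nonzero projection $z\in Z(N)$ such that $Z(Nz)=Zz$ and the fibers of $Nz$ are interpolated free group factors.

By Theorem 1.4(ii), these fibers are isomorphic to $\mathcal L$. Apply Lemmas 2.2 and 2.3 to the block $Nz$ over the abelian algebra $Az$. Together with Proposition 1.2, they give
$$Nz\cong_{Az}Nz*_{Az}(Az\otimes\mathcal L)\cong_{Az}\Psi(Nz,H),\qquad H=L^2(N)z\otimes_AzL^2(N).$$
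The bimodule $H$ is supported on the central projection $z$. Taking the direct sum with the identity on $N(1-z)$, we get $N\cong_A\Psi(N,H)$. Therefore
$$M\cong_A\Psi(N,H)*_AN_1=\Psi(N,H)*_NM\cong_A\Psi\big(M,\ L^2(M)z\otimes_AzL^2(M)\big),$$
where the last step is Proposition 1.2(iii).

The projection $z$ lies in $P$, and $R$ is ergodic by Lemma 3.1. By Lemma 3.2 and Proposition 1.2, the last algebra is isomorphic over $M$ to
$$\Psi\big(M,\ L^2(M)\otimes_AL^2(M)\big)\cong_MM*_A(A\otimes\mathcal L).$$
Proposition 2.4 completes the proof. $\square$

## 5. Dependence on the equivalence relation.

**Lemma 5.1.** *Let $R$ be ergodic and $\mu$ finite. Then $\Phi(R)$ is a free product of blocks whose relations generate $R$. It is a II$_1$ factor satisfying $(*)$, and $A'\cap\Phi(R)$ has no amenable summand.*

*Proof.* The relation $R$ is a countable union of finite relations, so the first assertion follows from (1). Also $\Phi(R)\cong_A(A\otimes\mathcal L)*_A\Phi(R)$. Thus $A'\cap\Phi(R)$ contains $1\otimes\mathcal L$, whose relative commutant is $A$ by Theorem 1.4(iii). This gives $(*)$ and the last assertion. Factoriality follows from Lemma 3.1. $\square$

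**Proposition 5.2.** *Let $R$ on $(X,\mu)$ and $R'$ on $(X',\mu')$ be ergodic and stably isomorphic. If $\mu(X)=\mu'(X')\in(0,\infty]$, there is a trace preserving isomorphism $\Phi(R,\mu)\cong\Phi(R',\mu')$.*

*Proof.* Suppose first that $\pi:(\tilde X,\nu)\to(X,\mu)$ is countable-to-one and measure preserving. Put $\tilde A=L^\infty(\tilde X,\nu)$. Remove the null set of points having zero conditional mass in their fibers. Then $\tilde R=(\pi\times\pi)^{-1}R$ is a relation, and
$$L^2(\tilde R)\cong L^2(\tilde A)\otimes_AL^2(R)\otimes_AL^2(\tilde A).$$
Hence $\Phi(\tilde R,\nu)\cong\tilde A*_A\Phi(R,\mu)$.

Now $\tilde A$ is a block over $A$ with relation $\mathrm{id}$. By Lemma 2.3, $\tilde A*_A\Phi(\mathrm{id})\cong_A\Phi(\mathrm{id})$. Since $\Phi(R)\cong_A\Phi(\mathrm{id})*_A\Phi(R)$, we obtain a trace preserving isomorphism
$$\Phi(\tilde R,\nu)\cong\Phi(R,\mu).\tag{3}$$

It remains to find a common extension of $R$ and $R'$. The stable isomorphism provides an ergodic relation $S$ on $X\sqcup X'$ restricting to $R$ and $R'$. Put $\tilde X=S\cap(X\times X')$. The two projections of $\tilde X$ are countable-to-one, and they pull $R$ and $R'$ back to the same equivalence relation. By (3), it suffices to find a measure on $\tilde X$ with marginals $\mu$ and $\mu'$.

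Let $\lambda\ll\mu$ and $\lambda'\ll\mu'$ have the same finite mass. Cover $\tilde X$ by partial maps $\sigma_1,\sigma_2,\dots$. At step $k$, put on the graph of $\sigma_k$ the largest measure whose marginals are dominated by what remains of $\lambda$ and $\lambda'$. Then subtract these marginals.

Let $\rho$ and $\rho'$ be the remainders after all steps. For each $k$, the image of $\rho$ under $\sigma_k$ is singular to $\rho'$. By ergodicity one of the remainders vanishes. They have equal masses, so both vanish. We have thus found a measure on $\tilde X$ with marginals $\lambda$ and $\lambda'$.

This settles the finite case. In the infinite case, write $\mu$ and $\mu'$ as countable sums of probability measures and match the terms. $\square$

**Corollary 5.3.** *If $R$ is ergodic and $\mu$ is infinite, then $\Phi(R,\mu)\cong\mathcal M(R)\otimes B(\ell^2)$. The fundamental group of $\mathcal M(R)$ is $\mathbf R_+^*$.*

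*Proof.* Write $M=\mathcal M(R)=\ast_A\,Q_i$ as in Lemma 5.1. Let $(e_{jk})_{j,k\ge0}$ be matrix units for $B(\ell^2)$, and let $\hat A=A\otimes\ell^\infty$. Then $M\otimes B(\ell^2)$ is generated by the following blocks over $\hat A$:
$$Q_i\otimes e_{00}+\hat A,\qquad W^*(\hat A,\,1\otimes e_{0k})\quad(k\ge1).$$
The first ones are free over $\hat A$ and generate $M\otimes e_{00}+\hat A$.

Consider a nonzero reduced word in the elements $x\otimes e_{00}$ with $E_A(x)=0$, and in $a\otimes e_{0k}$ and $a\otimes e_{k0}$ with $a\in A$. A letter $a\otimes e_{k0}$ can occur only first, and a letter $a\otimes e_{0k}$ only last. So the word has the form $x\otimes e_{jk}$ with $E_A(x)=0$ or $j\ne k$. Thus all the blocks are free over $\hat A$.

Condition $(*)$ passes from $M$ to $M\otimes B(\ell^2)$. The relation generated by these blocks is stably isomorphic to $R$. Theorem 4.2 and Proposition 5.2 give the first assertion.

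For $c>0$, the algebra $\Phi(R,c\mu)$ is $\Phi(R,\mu)$ with its trace multiplied by $c$. Both measures are infinite, so Proposition 5.2 gives an automorphism scaling the trace by $c$. $\square$

We now recover $R$ from the factor. The next lemma is an instance of the spectral gap argument of Popa [2007], [2008].

**Lemma 5.4.** *Let $M=\mathcal M(R)$. If $B\subseteq M$ and $B'\cap M$ has no amenable summand, then $B\preceq_MA$.*

*Proof.* Let $\tilde M=M*_AM_2$, where $M_2$ is a second copy of $M$. Rotating the two semicircular systems through the angle $\pi t/2$ gives a continuous group of automorphisms $\alpha_t$ with $\alpha_1(M)=M_2$. Changing the sign of the second system gives an automorphism $\beta$ with $\beta|_M=\mathrm{id}$ and $\beta\alpha_t=\alpha_{-t}\beta$.

The bimodule $L^2(\tilde M)\ominus L^2(M)$ is of the form $L^2(M)\otimes_AK\otimes_AL^2(M)$. Since $A$ is amenable, it is weakly contained in the coarse bimodule. As $Q=B'\cap M$ has no amenable summand, it follows that $Q'\cap\tilde M^\omega\subseteq M^\omega$.

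If $t_n\to0$ and $b_n\in B$ are unitaries, then $(\alpha_{t_n}(b_n))_n$ commutes with $Q$. Hence $\|\alpha_t(b)-E_M\alpha_t(b)\|_2\to0$ uniformly over unitaries $b\in B$. Moreover,
$$\|\alpha_{2t}(b)-b\|_2=\|(1-\beta)\alpha_t(b)\|_2\le2\|\alpha_t(b)-E_M\alpha_t(b)\|_2.$$
So for some $t=2^{-k}$ we have $\|\alpha_t(b)b^*-1\|_2\le1/2$ for all unitaries $b\in B$. Let $w$ be the element of least $2$-norm in the closed convex hull of these elements $\alpha_t(b)b^*$. Then $w\ne0$ and
$$\alpha_t(b)w=wb\qquad(b\in B).\tag{4}$$

Suppose that $B\not\preceq_MA$. Then $w^*w\in B'\cap\tilde M\subseteq M$ by Theorem 1.4(iii). The element $\alpha_t(w\beta(w^*))$ therefore has $2$-norm $\|w^*w\|_2\ne0$, and it satisfies (4) with $2t$ in place of $t$. After $k$ repetitions we have a nonzero solution of (4) with $t=1$. Then $Bw^*\subseteq w^*M_2$, contradicting Theorem 1.4(iii). $\square$

**Proposition 5.5.** *If $\mathcal M(R)\cong\mathcal M(R')$, then $R$ and $R'$ are stably isomorphic.*

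*Proof.* Identify the two factors, and call them $M$. Let $A=L^\infty(X)$ and $B=L^\infty(X')$ be the two abelian subalgebras. By Lemmas 5.1 and 5.4, $B\preceq_MA$ and $A\preceq_MB$.

Each vector of the $B$–$A$ bimodule $L^2(M)$ has a spectral measure on $X'\times X$. Let $K$ be the closed subspace of vectors whose spectral measure is carried by a Borel set with countable sections over $X$. Since $B\preceq_MA$, we have $K\ne0$.

The subspace $K$ is invariant under right multiplication by the spaces $V_\theta$ for $R$, and under left multiplication by the corresponding spaces for $R'$. By Lemma 3.1(i), it is an $M$–$M$ sub-bimodule. Hence $K=L^2(M)$. The same argument applies to sections over $X'$. So $L^2(M)$ is carried by a Borel set with countable sections in both directions.

By the Lusin–Novikov theorem, some nonzero vector $\xi$ is carried by the graph of a Borel bijection $\sigma:U\to U'$, with $U\subseteq X$ and $U'\subseteq X'$. The marginals of its spectral measure are absolutely continuous. After shrinking $U$ and $U'$, we may thus assume that $\sigma$ is nonsingular.

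We have $b\xi=\xi(b\circ\sigma)$ for $b\in B$. The partial isometry $v$ in the polar decomposition of $\xi$ satisfies the same identity, and
$$f=v^*v\in A'\cap M,\qquad f'=vv^*\in B'\cap M.$$
Conjugation by $v$ identifies the bimodule $fL^2(M)f$ with $f'L^2(M)f'$ along $\sigma$. Let $1_Y$ and $1_{Y'}$ be the central supports of $f$ and $f'$ in these relative commutants. By Lemma 3.1(iii), $\sigma$ carries $R|_Y$ onto $R'|_{Y'}$. $\square$

*Proof of Theorem 1.* Part (i) follows from Theorem 4.2, Lemma 5.1 and Corollary 5.3. Part (ii) consists of Propositions 5.2 and 5.5. Part (iii) is in Corollary 5.3. $\square$

## 6. Crossed products and continuous cores.

We use the classification of hyperfinite relations. Orbit relations of nonsingular actions of countable amenable groups are hyperfinite, as are their restrictions and subrelations (Connes, Feldman and Weiss [1981]). Ergodic hyperfinite relations of type II are all stably isomorphic, by Dye's theorem. Those of type III are classified by their associated flows, and there is exactly one of type III$_\lambda$ for each $0<\lambda\le1$ (see Krieger [1976]).

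*Proof of Theorem 4.* Let $M=A\rtimes F_n$. For each free generator $g$, partition $X$ into the fixed point set of $g$ and countably many Borel sets $U$ with $gU\cap U=\emptyset$. For each piece $U$, the algebra $W^*(A,u_g1_U)$ is a block. Its fibers are $\mathbf C$, $M_2(\mathbf C)$ or $L(\mathbf Z)$.

Distinct pieces for the same $g$ have disjoint domains and disjoint ranges. So a nonzero reduced word in the canonical generators of these blocks lies in $Au_w$ for a nontrivial reduced word $w\in F_n$. Thus $M$ is the free product of the blocks over $A$, and $R$ is the orbit relation.

We have $A'\cap M=\int^\oplus L(\operatorname{Stab}(x))\,d\mu(x)$. Almost all stabilizers are nontrivial, by ergodicity. There are countably many nontrivial cyclic subgroups of $F_n$, and each has infinitely many conjugates. Since $\mu$ is finite and invariant, none of them is the stabilizer on a set of positive measure.

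So almost all stabilizers are nonabelian free groups, and $(*)$ holds. By Lemma 3.1 and Theorem 1, $M\cong\mathcal M(R)$. Now apply Theorem 1(ii). $\square$

*Proof of Theorem 2.* By Shlyakhtenko [1997], $T_\Gamma$ is generated by a free family of generalized circular elements $c_{\gamma,k}$, for $\gamma\in\Gamma\cap(0,1]$ and $k\ge1$, where the modular group multiplies $c_{\gamma,k}$ by $\gamma^{it}$.

The core is generated by these elements and by $A=L(\mathbf R)=L^\infty(\mathbf R,e^{-x}dx)$. By Shlyakhtenko [1998], [1999], they form an $A$-valued circular system. The bimodule of $c_{\gamma,k}$ is that of the graph of translation by $\log\gamma$. So the core is $\Phi(R_\Gamma,e^{-x}dx)$, where $R_\Gamma$ is the orbit relation of $\log\Gamma$ on $\mathbf R$.

This relation is hyperfinite and ergodic, and it preserves Lebesgue measure. It is therefore stably isomorphic to the orbit relation $R_0$ of the toral automorphism in the statement. By Theorem 1(ii) and Corollary 5.3, the core is $\mathcal M(R_0)\otimes B(\ell^2)$. By the proof of Theorem 4,
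$$\mathcal M(R_0)\cong L^\infty(\mathbf T^2)\rtimes F_2=L(\mathbf Z^2\rtimes F_2).$$
The last sentence of the theorem follows from the identification by Hartglass and Nelson [2021] recalled in the introduction. $\square$

## 7. Groups acting on trees.

Let a countable non-amenable group $G$ act on a locally finite tree, minimally, cocompactly and without inversions. Assume that the vertex stabilizers are abelian. All vertex and edge stabilizers are then commensurable.

Let $H$ be an edge stabilizer. Let $G_0$ be the normal subgroup of elements that centralize some finite index subgroup of $H$. On the dual group $\hat H$, with Haar measure, define
$$R_G=\bigcup_{g\in G}\big\{(\chi,\chi')\ \big|\ \chi(ghg^{-1})=\chi'(h)\ \text{ for all }h\in H\cap g^{-1}Hg\big\}.$$

**Proposition 7.1.** *Suppose that $G_0$ acts nontrivially on the tree. Then $R_G$ is a relation, up to a null set. If it is ergodic, then $L(G)\cong\mathcal M(R_G)$.*

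*Proof.* Consider the quotient graph of groups. Let $d$ be its number of oriented edges. For an oriented edge $e$ starting at $v$, regard $G_e$ as a subgroup of $G_v$. Put
$$A=\bigoplus_eL(G_e),\qquad Q_1=\bigoplus_vM_{\deg v}\big(L(G_v)\big),\qquad Q_2=\bigoplus_{\{e,\bar e\}}M_2\big(L(G_e)\big),$$
with $A$ embedded diagonally in $Q_1$ and $Q_2$. Take the fundamental groupoid with one base point on each half-edge. The normal form theorem of Bass–Serre theory (Serre [1980]) gives
$$M:=M_d(L(G))=Q_1*_AQ_2.$$

Both $Q_1$ and $Q_2$ are blocks with finite dimensional fibers. For $Q_2$ this is clear. For $Q_1$, apply Remark 2.1 with the central subalgebra $\bigoplus_vL(H_v)$, where $H_v$ is the intersection of the edge groups at $v$.

To verify $(*)$, we must show for every edge stabilizer $H$ that $P_H=L(H)'\cap L(G)$ is non-amenable with center $L(H)$.

Since $G$ is not amenable, it preserves no vertex, end or pair of ends. A normal subgroup that acts nontrivially then acts minimally and has the same property. Indeed, its fixed subtree, its minimal subtree and any finite invariant set of ends are canonical, hence $G$-invariant. So there are hyperbolic elements $g_1,g_2\in G_0$ with no end in common, such that the axis of $g_1$ contains the edge with stabilizer $H$. Passing to powers, we may assume that they generate a free group.

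Choose a finite index subgroup $H_1\subseteq H$ centralized by $g_1$ and $g_2$. Let $P_1=L(H_1)'\cap L(G)$. It contains $L(\langle g_1,g_2\rangle)$, so it has no amenable summand.

Let $g$ be in the Fourier support of an element of $Z(P_1)$. Then $g$ has a finite orbit under conjugation by $\langle g_1,g_2\rangle$, so it commutes with nonzero powers of $g_1$ and $g_2$. It therefore fixes their four ends, and so fixes the axis of $g_1$ pointwise. Thus $g\in H$, and
$$L(H_1)\subseteq Z(P_1)\subseteq L(H)\subseteq P_1.$$

Decompose $P_1$ over its center. Its fibers are non-amenable factors, and the fibers of $L(H)$ are finite dimensional abelian subalgebras. Each fiber of $P_H=L(H)'\cap P_1$ is the direct sum of the corners given by the minimal projections of that subalgebra. This proves $(*)$.

The spectral measure of $\delta_g$ in the $L(H)$–$L(H)$ bimodule $\ell^2(G)$ is Haar measure on the $g$th set in the definition of $R_G$. Let $R$ be the relation generated by $Q_1$ and $Q_2$. By Lemma 3.1(iii), $R_G=R|_{\hat H}$.

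The projection $1_{\hat H}$ has central support $1$ in $M$, so $\hat H$ meets almost every $R$-class. If $R_G$ is ergodic, then so is $R$, and $M$ is a factor. Theorem 1 gives $L(G)\cong\mathcal M(R)\cong\mathcal M(R_G)$. $\square$

*Proof of Theorem 3.* Let $G$ act on the minimal subtree of its Bass–Serre tree, and write $H=\langle h\rangle$. Here $G_0=\ker\Delta$. If $G_0$ acted trivially, it would be abelian and $G$ would be solvable. So Proposition 7.1 applies.

If $\Delta(G)\subseteq\{\pm1\}$, then, since $G$ is finitely generated, some nontrivial subgroup of $H$ is normal in $G$. This is excluded because $G$ is i.c.c. Hence $|\Delta(G)|\ne\{1\}$.

For $g\in G$, write $H\cap g^{-1}Hg=\langle h^{p}\rangle$ and $gh^pg^{-1}=h^q$, with $p=p(g)>0$. Identify $\hat H$ with $[0,1)$. The element $g$ contributes to $R_G$ the pairs $(s,s')$ with
$$qs-ps'\in\mathbf Z.$$
So $R_G$ is contained in the orbit relation of the solvable group $\mathbf Q\rtimes\mathbf Q^*$ acting on $\mathbf R$, and is hyperfinite. Its Radon–Nikodym cocycle takes values in $|\Delta(G)|$, and it takes each of these values on a non-null set.

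We claim that the kernel of this cocycle is ergodic. For $g\in G_0$, the kernel contains the rotation by $1/p(g)$. It thus suffices to show that $p$ is unbounded on $G_0$.

Suppose that it is bounded. Then the centralizer $C$ of $G_0$ is nontrivial. As in the proof of Proposition 7.1, $C\subseteq H$. So $C$ is an infinite cyclic normal subgroup of $G$, which forces $\Delta(G)\subseteq\{\pm1\}$. This contradiction proves the claim.

It follows that $R_G$ is ergodic and that the nonzero part of its ratio set is the closure of $|\Delta(G)|$. So $R_G$ has type III$_\lambda$ if $|\Delta(G)|=\lambda^{\mathbf Z}$ with $0<\lambda<1$, and type III$_1$ otherwise. The result follows from Theorem 1 and the classification of hyperfinite relations. $\square$

**Example 7.2.** Let $T\in GL_k(\mathbf Z)$ have no root of unity as an eigenvalue. For $2\le|n|<|m|$, let
$$G=\mathbf Z^k\rtimes BS(n,m),$$
where $a$ acts trivially and $t$ acts by $T$. Let $h(T)$ be the entropy of the dual automorphism $\hat T$ of $\mathbf T^k$. Then *the pair $\big(|n/m|,\,h(T)\big)$ is a complete isomorphism invariant for the factors $L(G)$.*

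Indeed, $G/G_0$ is cyclic, so Proposition 7.1 applies, with $\hat H=\mathbf T^k\times[0,1)$. An element whose exponent sum in $t$ is $j$ acts on the first coordinate by $\hat T^j$. On the second it acts as in the preceding proof, with derivative of absolute value $|m/n|^j$. The relation is again hyperfinite.

The ergodic components of the kernel of the Radon–Nikodym cocycle are the sets $\{y\}\times[0,1)$. So $R_G$ is ergodic of type III$_0$. Its associated flow is the suspension of $\hat T^{\pm1}$ under the constant ceiling $\log|m/n|$.

The automorphism $\hat T$ is Bernoulli (Katznelson [1971]). The eigenvalues of the flow therefore determine the ceiling, and its entropy then determines $h(T)$. Conversely, these two numbers determine the flow (Ornstein [1970]). Apply Theorem 1(ii).

## 8. Questions.

**Question 8.1.** Is there a version of Theorem 1 for conditional expectations that preserve no trace? The invariant should combine the relation $R$ with the modular eigenvalues, and should reduce to $\Gamma$ when $A=\mathbf C$.

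**Question 8.2.** What is the classification when the abelian amalgam is replaced by the hyperfinite II$_1$ factor, and the blocks by its finite index extensions?

**Question 8.3.** Can the trace-scaling flows on the factor of Theorem 2 that come from the factors $T_\Gamma$ be characterized intrinsically?
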